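\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\length}{length}

\title[Skolem--Mahler--Lech for algebraic power series]
{A Skolem--Mahler--Lech theorem for algebraic power series with general branching}
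\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is an open problem whether the Skolem--Mahler--Lech theorem extends from rational to algebraic power series in characteristic zero. We prove that it does for integral elements of function fields with general branching, apart from finitely many fields in each degree and genus. Precisely, consider the subfields of $\CC((t))$ of given degree and genus that are simply branched over $\CC^*$, at points whose ratios are pairwise distinct. In all but finitely many of them, up to scaling, every nonpolynomial series integral over $\CC[t]$ has only finitely many zero coefficients. No dominant singularity is required. The proof runs the method of Vojta and Faltings along the Gauss--Manin connection of a Hurwitz space, and draws its arithmetic positivity from congruences modulo large primes.
\end{abstract}

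\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given a Laurent series $f=\sum a(n)t^n$, put
\[
\mathcal Z(f)=\{n\in\NN : a(n)=0\}.
\]
For rational series in characteristic zero, these sets are described by a classical result.

\begin{theoremA}[Skolem, Mahler, Lech]
If $f\in\CC[[t]]$ is rational, then $\mathcal Z(f)$ differs by a finite set from a finite union of arithmetic progressions.
\end{theoremA}

In characteristic $p$ one can go beyond rational series. By Christol's theorem \cite{Ch79}, the set $\mathcal Z(f)$ is recognized by a finite automaton whenever $f$ is algebraic over $\mathbb F_q(t)$. Derksen \cite{De07} and Adamczewski and Bell \cite{AB12} treated infinite ground fields, and Adamczewski, Bostan and Caruso \cite{ABC} obtained a much sharper quantitative form of Christol's theorem. The last paper begins by pointing out what is missing in characteristic zero: it is not known whether Theorem~A holds for algebraic power series. This problem is recorded by Zannier \cite[p.~176]{Za09}, and it is a special case of a question of Rubel \cite{Ru83} on linear differential equations.

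If $f$ has a single singularity on its circle of convergence, asymptotic analysis shows that $\mathcal Z(f)$ is finite. That argument already fails for a pair of complex conjugate singularities, a situation which is stable under real perturbations. In this paper we prove a finiteness theorem that makes no assumption on the absolute values of the singularities.

\subsection{Statement of the main result}

Let $L$ be a subfield of $\CC((t))$ of finite degree $d\geq2$ over $\CC(t)$. It is the function field of a smooth projective curve, on which $t$ defines a cover of $\PP^1$. Let $\lambda_1,\dots,\lambda_r$ be the branch points of this cover that lie in $\CC^*$.

\begin{definition}
The field $L$ has \emph{general branching} if
\begin{enumerate}[(i)]
\item every $\lambda_i$ has exactly $d-1$ preimages;
\item the ratios $\lambda_i/\lambda_j$, $i\neq j$, are pairwise distinct.
\end{enumerate}
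An element $f\in L$ is \emph{regular} if $f\,dt$ has no pole above $\CC^*$.
\end{definition}

Nothing further is assumed above $0$ and $\infty$. Every element integral over $\CC[t]$ is regular. We say that two fields differ by a \emph{scaling} if a substitution $t\mapsto ct$ carries one to the other.

\begin{theorem}\label{thm:main}
Fix $d\geq 2$ and $g\geq0$. Up to scaling, all but finitely many fields $L\subset\CC((t))$ of degree $d$ and genus $g$ with general branching have the following property: the set $\mathcal Z(f)$ is finite for every regular $f\in L\setminus\CC[t,t^{-1}]$. For the exceptional fields, all the ratios $\lambda_i/\lambda_j$ are algebraic.
\end{theorem}

Thus the conclusion holds as soon as one ratio $\lambda_i/\lambda_j$ is transcendental, or has degree or height larger than a constant depending only on $d$ and $g$.

\begin{remark}
Some condition like (ii) is needed for finiteness, as the series $\sqrt{P(t^2)}$ show. Theorem~\ref{thm:main} does not settle the whole problem. We do not prove that the finite exceptional set is empty, and we do not treat special branching or series that are not regular.
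\end{remark}

\subsection{Applications}

The theorem covers the most familiar algebraic series.

\begin{corollary}\label{cor:main}
Fix $d\geq2$ and $h\geq1$.
\begin{enumerate}[\rm (a)]
\item Consider the polynomials $P=1+\cdots\in\CC[t]$ of degree $d$ whose roots are simple and satisfy {\rm(ii)}. With finitely many exceptions up to scaling, $\mathcal Z(Q/\sqrt P)$ is finite for every nonzero $Q\in\CC[t]$.
\item Consider the polynomials $P=y+\cdots\in\CC[y]$ of degree $d$ with $d-1$ distinct nonzero critical values satisfying {\rm(ii)}. With finitely many exceptions up to $P(y)\mapsto P(cy)/c$, the compositional inverse of $P$ has finitely many zero coefficients.
\item In the space of polynomials $A(t,y)$ that are monic of degree $d$ in $y$ and of degree at most $h$ in $t$, there is a dense Zariski open set on which every root $f\in\CC[[t]]$ of $A$ has finitely many zero coefficients.
\end{enumerate}
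\end{corollary}

In (c), the equations $a(n)=0$ define infinitely many hypersurfaces, whose union need not lie in any proper closed set. The point is that a single open set works, algebraic points included.

\subsection{Comparison with previous methods}

Three earlier lines of work are relevant.

\medskip
(1) \emph{Skolem's method} interpolates $a(n)$ by $p$-adic analytic functions. Bell, Burris and Yeats \cite{BBY} extended it to recurrences with polynomial coefficients whose first and last coefficients are constant. It does not apply to algebraic series in general: already $\binom{2n}{n}$ has no such interpolation.

\medskip
(2) \emph{Combinatorial arguments}, due to B\'ezivin \cite{Be89} and Methfessel \cite{Me00}, give the conclusion of Theorem~A for recurrences with polynomial coefficients up to a set of density zero. They do not give finiteness.

\medskip
(3) \emph{Diophantine approximation in families} is closest to our approach. For a power sum $\sum\alpha_i\lambda_i(z)^n$ depending on a point $z$ of a curve, Amoroso, Masser and Zannier \cite{AMZ} used Thue's method to bound the height of the zeros $z$ independently of $n$. Here the power sum is replaced by a period, the base has any dimension, and we must bound the degree of $z$ as well as its height.

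\medskip
Over a base of dimension $b$, we use $b+1$ widely spaced zeros at once. The descent is that of Vojta \cite{Vo91} and Faltings \cite{Fa91}, with a multiplicity estimate in the style of Philippon \cite{Ph86}. Two ideas come from OpenAI's preprint on the irrationality exponent of $\pi$ \cite{OAI}: separated weights can be used along a foliation, and a leaf can be altered beyond a certain order without changing weighted orders of vanishing. No result of that preprint is used. Lemma~\ref{lem:degree} adapts to difference equations Shidlovskii's determinant and the principle of the Chudnovskys \cite{CC85} that one solution controls the size of an operator. Lemma~\ref{lem:galois} is a variant of Gabber's torus argument, as used by Katz \cite{Ka12}.

Characteristic $p$ enters in Proposition~\ref{prop:positive}. Modulo $p$, a horizontal vector of index $n$ lies in a proper subspace determined by the last base-$p$ digit of $n$. As in Christol's theorem, the source of this constraint is the Cartier operator.

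\subsection{Organization of the paper}

Section~\ref{sec:family} states a height inequality for recurrences in families, Theorem~\ref{thm:height}. Sections~\ref{sec:positive} and~\ref{sec:transport} provide the global and local estimates, and Section~\ref{sec:descent} proves the inequality. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are deduced in Section~\ref{sec:curves}.

\section{A height inequality in families}\label{sec:family}

Absolute values on number fields extend the usual ones on $\QQ$. Sums over places carry the weights that make the Weil height $h$ absolute. We put $h^+=1+h$.

\subsection{Admissible systems}

Let $K\subset\CC$ be a number field, and let $B$ be a smooth geometrically irreducible closed subvariety of an affine space over $K$, of dimension $b\geq1$. We assume that $K[B]$ is finite, free and \'etale over a ring $K[z_1,\dots,z_b,1/\Delta]$, and we write $\partial_j=\partial/\partial z_j$. Any variety has a dense open subset of this kind. The \emph{Gauss norm} of an element of $K[B]$ at a finite place is the largest Gauss norm of its coordinates in a fixed basis.

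Let $r\geq 2$, and let $q\in\ZZ[s]$ have only rational roots, all smaller than an integer $n_0$. We consider $r\times r$ matrices $M(s)^{\pm1}$, $\Gamma_1(s),\dots,\Gamma_b(s)$ over $K[B][s,1/q]$, such that $M(s)^{\pm1}$ and the $\Gamma_j(s)/s$ are finite at $s=\infty$. We assume that the system
\[
\nabla_s:\qquad \partial_jY=\Gamma_j(s)Y\qquad(1\leq j\leq b)
\]
is integrable, and that $M(s)$ carries its solutions to those of $\nabla_{s+1}$.

\begin{definition}\label{def:adm}
These data, together with row vectors $a_n\in K[B]^r$ for $n\geq n_0$, form an \emph{admissible system} if the following conditions hold.
\begin{enumerate}[(A1)]
\item The eigenvalues $\lambda_i$ of $M(\infty)$ belong to $K[B]$, and the map $\lambda=(\lambda_1:\dots:\lambda_r)$ is generically finite onto its image.
\item For every algebraically closed field $\Omega\supset K(B)$, the Galois group of $Y(s+1)=M(s)Y(s)$ over $\Omega(s)$ contains $\mathrm{SL}_r$.
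\item The system $\nabla_{n_0}$ has regular singularities. The Zariski closure of its monodromy group is connected and has no nontrivial character. At almost all finite places, its solutions converge in the generic open unit polydisc.
\item There is a nonempty open interval $I\subset(0,1)$ with the following property. If $p$ is a large prime and $n/p\in I+\ZZ$, then $p\nmid q(n)$, and the matrix $\Psi_{p,n}$ such that $\partial_1^pY=\Psi_{p,n}Y$ for solutions of $\nabla_n$ is nonzero modulo every place above $p$.
\item The vector $a_n$ is a nonzero solution of the dual of $\nabla_n$. It is given by polynomials of degree and height $O(n)$.
\end{enumerate}
\end{definition}

Up to sign, $\Psi_{p,n}$ reduces to the $p$-curvature of $\nabla_n$ along $\partial_1$. Admissibility is preserved when we shrink $B$ or enlarge $K$.

\begin{theorem}\label{thm:height}
For every admissible system, there are a constant $c>0$ and a dense open set $B^0\subset B$, defined over $\Qb$, with the following property. If $z\in B^0(\Qb)$ and $n$ is large in terms of $z$, then every $x\in\PP^{r-1}(\Qb)$ such that $a_n(z)\,x=0$ satisfies
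\[
h(x)\geq c\,n\,h^+(z).
\]
\end{theorem}

We fix an admissible system until the end of Section~\ref{sec:descent}.

\subsection{Arithmetic intersections}

We use adelic line bundles \cite{Zh95}, written additively, with intersection numbers normalized to be independent of the number field. Omitting the bar means forgetting the metrics. For a rational map $\phi$ to a projective space, $\bar L_\phi$ is the pullback of $\mathcal O(1)$ with the maximum norms, on a projective birational model where $\phi$ is a morphism. It is nef. Intersection numbers of nef bundles are nonnegative.

The symbol $[\kappa]$ denotes a trivial bundle with constant metrics and height $\kappa$. Intersecting with $[1]$ gives geometric intersection numbers. We write $\bar L\preceq\bar L'$ if $\bar L'-\bar L$ has nonnegative intersection with every product of nef bundles on every birational model.

For $z\in B(\CC_v)$, let $\|z\|_v$ be the maximum of $1$ and the absolute values of the affine coordinates of $z$, multiplied by $\exp(1)$ if $v$ is archimedean. This defines a metrized hyperplane bundle $\bar H$ on the closure of $B$. Its height function is $h^+$, and $\bar H-[1]$ is nef.

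A nonzero rational section is \emph{small} if, on a dense Zariski open set, its norm is at most $1$ at every place. We use three known facts. In the first two, the variety has dimension $e$.

\begin{enumerate}[(F1)]
\item For a rational section $\sigma$ of $\bar L$ and a product $\bar{\mathbf M}$ of $e$ nef bundles,
\[
\bar{\mathbf M}\cdot\bar L=\bar{\mathbf M}\cdot\dv\sigma-\sum_v\int\log\|\sigma\|_v\,c_1(\bar{\mathbf M})_v,
\]
where the measures are positive \cite{CT09}. If $\sigma$ is small, then $\dv\sigma$ is effective and $\bar{\mathbf M}\cdot\dv\sigma\leq\bar{\mathbf M}\cdot\bar L$.

\item If $L,L'$ are nef and $L^e>eL^{e-1}L'$, then a multiple of $L-L'$ has a nonzero section (Siu; see \cite[Theorem 2.2.15]{La04}). If $\bar L,\bar L'$ are nef and $\bar L^{e+1}>(e+1)\bar L^e\bar L'$, then a multiple of $\bar L-\bar L'$ has a small global section (Yuan \cite[Theorem 2.2]{Yu08}, extended to nef bundles by continuity).

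\item For a family of $k$-dimensional subvarieties of $\PP^{r-1}$, the Deligne pairing of $k+1$ copies of $\bar{\mathcal O}(1)$ is the bundle $\bar L_\phi$ of the Chow map $\phi$, up to a change of archimedean metrics bounded in terms of $r$ and the degree \cite[\S1]{Zh96}.
\end{enumerate}

We need B\'ezout's inequality in a form that lets the equations depend on the subvariety being cut.

\begin{lemma}\label{lem:bezout}
Let $\X$ be an integral projective variety over a number field, and let $\bar T$ be nef. Let $Z\subset\X$ be integral of codimension $k$, with $\mathcal O_{\X,Z}$ regular, and let $\mathcal I\subset\mathcal O_{\X,Z}$ be an ideal primary to the maximal ideal. Suppose that, for every integral $Y\supsetneq Z$, there are a bundle $\bar L$ with $\bar T-\bar L$ nef and an element of $\mathcal I\cdot L$ whose restriction to $Y$ is small. Then, for every product $\bar{\mathbf M}$ of $\dim Z+1$ nef bundles,
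\[
\length(\mathcal O_{\X,Z}/\mathcal I)\;\bar{\mathbf M}\cdot Z\leq\bar{\mathbf M}\cdot\bar T^k\cdot\X .
\]
\end{lemma}

\begin{proof}
Let $\mu(Y)$ be the Samuel multiplicity of $\mathcal I$ in $\mathcal O_{Y,Z}$. If $\sigma\in\mathcal I$ is nonzero on $Y$, passing to the quotient by $\sigma$ does not decrease this multiplicity. By additivity,
\[
\mu(Y)\leq\sum_{Y'\supset Z}\ord_{Y'}(\sigma)\,\mu(Y').
\]
Induction on $\dim Y$ and (F1) give $\mu(Y)\,\bar{\mathbf M}\cdot Z\leq\bar{\mathbf M}\cdot\bar T^{\dim Y-\dim Z}\cdot Y$. In a regular local ring, the multiplicity of an ideal is at least its colength.
\end{proof}

\subsection{Horizontal subvarieties}

An irreducible closed subvariety $Z$ of $B\times\PP^{r-1}$, over $\Qb$, is \emph{$n$-horizontal} if it is invariant under parallel transport for $\nabla_n$. Its fibres $Z_z$ are projectively equivalent. They are irreducible, because the closure of the monodromy group is connected. Their Chow forms define a morphism $\mathrm{Ch}_Z$ on $B$, whose bundle we denote by $\bar L_Z$.

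We say that $Z$ has \emph{complexity at most $C$} if its fibres have degree at most $C$, it is defined over an extension of $K$ of degree at most $C$, and
\[
\bar L_Z\preceq Cn\bar H .
\]
By (A5), the hyperplanes $a_n(z)X=0$ have bounded complexity. From now on, constants implied by $\ll$ and $\gg$ depend only on the system and on $C$.

\begin{lemma}\label{lem:complexity}
Let $Z$ be $n$-horizontal of complexity at most $C$.
\begin{enumerate}[\rm (a)]
\item We have $h(\mathrm{Ch}_Z(z))\ll n\,h^+(z)$ for all $z\in B(\Qb)$.
\item For given $n$ and $C$, there are finitely many such $Z$.
\item The fibrewise linear span of $Z$, and every component of its fibrewise singular locus, are $n$-horizontal of complexity $\ll1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The point $z$ is cut out by small sections of $\bar H+[h(z)]$. Lemma~\ref{lem:bezout} gives $h(\mathrm{Ch}_Z(z))\leq\bar L_Z\cdot(\bar H+[h(z)])^b$, which proves (a). Since $Z$ is determined by one fibre, (b) follows from Northcott's theorem.

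The varieties in (c) are horizontal because parallel transport is linear. On each piece of a finite stratification of the Chow variety, the Chow form of the span is given by fixed polynomials in the Chow coordinates. So is the Chow form of the union of the components of the singular locus of a given dimension. The Chow form of one component is a factor of the latter. By the lemmas of Gauss and Gelfond, each variety $Z'$ in (c) therefore satisfies $\bar L_{Z'}\preceq C'(\bar L_Z+[1])$ with $C'\ll1$. The degrees and the number of conjugates are bounded as well.
\end{proof}

Put $m=b+1$. A statement holds for \emph{sufficiently lacunary} $(n_1,\dots,n_m)$ if it holds whenever $n_1$ is large and each $n_{i+1}$ is large in terms of $n_1,\dots,n_i$. The thresholds may depend on the system and on $C$.

\section{Horizontal subspaces have large height}\label{sec:positive}

\subsection{A geometric lower bound}

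Call an irreducible complex curve $\Sigma\subset B$ \emph{generic} if it lies in no proper subvariety defined over $\Qb$. We replace it by its normalization. For a projective point or a linear subspace over $\CC(\Sigma)$, we write $\deg$ for its height, that is, the degree of the associated map, in Pl\"ucker coordinates for a subspace.

\begin{lemma}\label{lem:degree}
There is $c_0>0$ with the following property. Let $\Sigma$ be generic, let $n$ be large in terms of $\Sigma$, and let $0<k<r$. Then every nonzero proper horizontal subbundle $W$ of $\bigwedge^k\nabla_n$ over $\Sigma$ satisfies
\[
\deg W\geq c_0\,n\deg(\lambda|_\Sigma).
\]
\end{lemma}

\begin{proof}
Put $F=\CC(\Sigma)$ and $\mu=\binom rk$. In this proof, $M$ stands for $\bigwedge^kM$. Applying the matrices $M(n)^{\pm1}$ to $W$, we obtain horizontal subbundles $W_n$ for all $n\geq n_0$, with $W_{n+1}=M(n)W_n$.

\smallskip
\emph{Step 1. For large $n$, we have $\deg W_n=\delta n+O(1)$ for some $\delta=\delta(W)$. The threshold and the error depend only on $\Sigma$.}

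Let $y$ be a point at infinity of $\Sigma$. Choose a cyclic vector for the exterior power of $\bigwedge^k\nabla_s$ of order $\rk W$, with $s$ an indeterminate. Fuchs's criterion holds at $y$ for all large integers $s$, hence for $s$ indeterminate. The exponents at $y$ are algebraic functions of $s$. Modulo $\ZZ$, they are permuted by $s\mapsto s+1$, since $\nabla_s\simeq\nabla_{s+1}$. The symmetric functions of their derivatives are thus periodic rational functions, so they are constant. Hence each exponent has the form $\kappa s+\kappa'$.

Let $\phi_n$ be a multivalued horizontal generator of $\det W_n$, chosen compatibly with $M$. Its order at $y$ is $\kappa n+O(1)$ for one of the finitely many $\kappa$. This order changes by $O(1)$ from $n$ to $n+1$, so $\kappa$ is constant beyond a threshold independent of $W$. As $\phi_n$ has no zero on $\Sigma$, we have $\deg W_n=-\sum_y\ord_y\phi_n$, and the claim follows.

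\smallskip
\emph{Step 2. The subspaces $W_n$ determine the recurrence.}

Let $j$ be large and put $M_j(s)=M(s+j-1)\cdots M(s)$. This matrix is proportional to a matrix $T_j$ over $F[s]$ with coprime entries of degree at most $C_1j$. Let $\mathcal K$ be the $F$-vector space of matrices $T$ over $F[s]$, of degree at most $2C_1j$, such that
\begin{equation}\label{eq:conditions}
T(n)W_n\subset W_{n+j}\qquad(n_0\leq n\leq C_2j).
\end{equation}
We claim that, for a suitable $C_2$, the space $\mathcal K$ consists exactly of the multiples of $T_j$ by scalar polynomials within the degree bound. Here $C_1$ and $C_2$ depend only on the system.

Let $T\in\mathcal K$, put $E=M_j^{-1}T$, and put $E_i(s)=M_i(s)^{-1}E(s+i)M_i(s)$. The $E_i$ span a difference module $\mathcal E$ over $F(s)$, with a basis $E_0,\dots,E_{\rho-1}$, where $\rho\leq\mu^2$. The exterior product of this basis has degree $O(j)$ in $s$. If $C_2$ is large, the basis therefore specializes to a basis of the fibre $\mathcal E_n$ at some integer $n\in[n_0,C_2j-\mu^2]$. By \eqref{eq:conditions}, $\mathcal E_n$ preserves $W_n$. Since $\mathcal E_{n+1}=M(n)\mathcal E_nM(n)^{-1}$, this holds for every $n\geq n_0$. Thus $\mathcal E$ generates a proper subalgebra of the matrix algebra, stable under the shift.

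By (A2) and the Tannakian correspondence \cite[Chapter 1]{PS97}, we get a proper $\mathrm{SL}_r$-stable subalgebra of $\mathrm{End}(\bigwedge^k\Omega^r)$, where $\Omega=\overline F$. Its radical is zero by irreducibility. Its central idempotents are fixed by the connected group $\mathrm{SL}_r$, so it is simple. It therefore yields a tensor decomposition of $\bigwedge^k\Omega^r$. A tensor product of two nontrivial representations of $\mathrm{SL}_r$ is never irreducible, so the subalgebra consists of scalars. Hence $E$ is scalar, which proves the claim.

\smallskip
\emph{Step 3. Comparison of heights.}

By Gauss's lemma, $\deg\mathcal K=(\dim\mathcal K)\deg T_j$, where $\deg T_j$ is the height of the vector of all coefficients of $T_j$. The leading coefficient of $T_j$ is proportional to $M(\infty)^j$. The height of a matrix is at least that of its vector of eigenvalues. Hence
\[
\deg\mathcal K\geq C_1j^2\deg(\lambda|_\Sigma)/r .
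\]
On the other hand, the $n$-th condition in \eqref{eq:conditions} defines a subspace of height at most $\mu(\deg W_n+\deg W_{n+j})$, and heights are subadditive under intersection. So $\deg\mathcal K\leq C_3\delta j^2+O(j)$, with $C_3$ depending only on the system. Letting $j\to\infty$ gives $\delta\geq C_1\deg(\lambda|_\Sigma)/(rC_3)$. Step~1 completes the proof.
\end{proof}

\subsection{An arithmetic lower bound}

\begin{proposition}\label{prop:positive}
Let $(n_1,\dots,n_m)$ be sufficiently lacunary. For each $i$, let $W_i\neq B\times\PP^{r-1}$ be $n_i$-horizontal, with linear fibres and complexity at most $C$. Then
\[
\bar L_{W_1}\cdots\bar L_{W_m}\gg n_1\cdots n_m .
\]
\end{proposition}

\begin{proof}
Write $\bar L_i=\bar L_{W_i}$. It is the bundle of the Pl\"ucker map of $W_i$.

\smallskip
\emph{Step 1. Geometric intersections.}

Let $i\leq b$. Cut $B$ by very general members of the linear systems defining $L_1,\dots,L_{i-1}$, and by $b-i$ very general members of the one defining $L_\lambda$. The components of the intersection are generic curves. By Lemma~\ref{lem:complexity}(b), finitely many curves suffice once $n_1,\dots,n_{i-1}$ are given. Lemma~\ref{lem:degree}, with $k=1$, gives
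\[
L_1\cdots L_i\,L_\lambda^{b-i}\geq c_0n_i\,L_1\cdots L_{i-1}\,L_\lambda^{b-i+1}.
\]
Since $L_\lambda^b>0$ by (A1), the number $\delta=L_1\cdots L_b$ satisfies $\delta\gg n_1\cdots n_b$.

For $i\leq b$, let $\psi_i:B\dashrightarrow\PP^1$ be given by two general linear forms in the Pl\"ucker coordinates of $W_i$. Then $\psi=(\psi_1,\dots,\psi_b)$ has degree $\delta$. We may take roots of unity as coefficients, because they are Zariski dense. Then $\bar L_{\psi_i}\preceq\bar L_i+[r]$.

Put $\bar E=\sum_{i\leq b}\bar L_{\psi_i}/n_i$. We have $E^b\gg1$, $E^{b-1}H\ll1$ and $EH^{b-1}\ll1$. By (F2), there are integers $C_1\ll1$ and $k_0$ such that $\bar F=k_0C_1\bar E$ has integer coefficients and $F-k_0H$ has a nonzero section $\varpi$.

Let $\mathcal B$ be the projective closure of the graph of $\psi$ over the ring of integers of a field of definition. We may assume that $\varpi$ is integral. Put $\mathcal S_j=H^0(\mathcal B,jF)$. The module $\bigoplus_j\mathcal S_j$ is finite over the corresponding graded ring of $(\PP^1_\ZZ)^b$, which is spanned by monomials of norm $1$. Hence the $\ZZ$-modules $\mathcal S_j$ are generated by sections whose archimedean norms are bounded independently of $j$.

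For given $n_1,\dots,n_b$, finitely many choices of all these objects suffice. We may thus regard them as fixed while $n=n_m$ tends to infinity.

\smallskip
\emph{Step 2. A linear form satisfying many congruences.}

Let $k-1$ be the dimension of the fibres of $W_m$, and put $\mu=\binom rk$. By (A3), the Pl\"ucker line of $W_m$ is spanned by a solution $\phi\in\Qb[B]^\mu$ of $\bigwedge^k\nabla_n$.

Let $R\ll1$ be a large integer, to be chosen in Step 3. Let $\mathcal P$ be the set of primes $p$ with $n/p\in R+I$. By the prime number theorem,
\[
\vartheta=\sum_{p\in\mathcal P}\log p\gg n .
\]
For $p\in\mathcal P$, let $\Psi$ be the analogue of $\Psi_{p,n}$ for $\bigwedge^k\nabla_n$. It is nonzero modulo every place above $p$, by (A4) and because $\mathfrak{gl}_r$ acts faithfully on the $k$-th exterior power when $p>r$. Its entries are $p$-integral polynomials of degree at most $C_2p$. Choose a $p$-integral combination $\rho_p$ of its rows that has integral coefficients and is nonzero modulo every place above $p$. We have $\Psi\phi=\partial_1^p\phi$, and $\partial_1^p/p!$ does not increase Gauss norms. So the Gauss norms above $p$ satisfy
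\begin{equation}\label{eq:congruence}
|\rho_p\phi|_v\leq p^{-1}|\phi|_v .
\end{equation}

Put $j=\lceil C_2n/(Rk_0)\rceil$. We view $\rho_p$ as a vector of sections of $jk_0H$, so that $\varpi^j\rho_p\in\mathcal S_j^\mu$. Consider the lattice
\[
\Lambda=\bigcap_{p\in\mathcal P}\bigl(p\,\mathcal S_{2j}^\mu+\mathcal S_j\,\varpi^j\rho_p\bigr)\subset\mathcal S_{2j}^\mu .
\]
The fibres of $\mathcal B$ above large primes are geometrically integral, and $\varpi$ is nonzero on them. Multiplication by $\varpi^j\rho_p$ is therefore injective modulo $p$. So the logarithm of the index of $\Lambda$ is $(\mu\rk\mathcal S_{2j}-\rk\mathcal S_j)\vartheta$. Moreover $\rk\mathcal S_j/\rk\mathcal S_{2j}\to2^{-b}$. By Minkowski's theorem, there is a nonzero row $\ell\in\Lambda$ whose archimedean sup norms satisfy
\begin{equation}\label{eq:minkowski}
\log\|\ell\|\leq(1-2^{-b-1}/\mu)\,\vartheta+O(\log n).
\end{equation}

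\smallskip
\emph{Step 3. We have $\ell\phi\neq0$.}

Fix once and for all a curve $\Sigma_0$ cut out on $B$ by $b-1$ very general hyperplanes. On $\Sigma_0$, the row $\ell$ is nonzero, and $\deg\ell\leq2jF\cdot H^{b-1}\leq C_3n/R$, where $C_3\ll1$ is independent of $R$.

Suppose that $\ell\phi=0$. The common kernel of $\ell$ and its covariant derivatives along $\Sigma_0$ is then a nonzero proper horizontal subbundle $W$. Taking the exterior product of $\ell$ and its first independent derivatives gives $\deg W\leq\mu\deg\ell+O(1)$. This contradicts Lemma~\ref{lem:degree} if $R>\mu C_3/c_0$.

\smallskip
\emph{Step 4. Conclusion.}

Apply (F1) to the section $\ell\phi$ of $2j\bar F+\bar L_m$, with $\bar{\mathbf M}=\bar L_{\psi_1}\cdots\bar L_{\psi_b}$. We have $\bar{\mathbf M}\cdot\bar F=0$, since $\bar{\mathcal O}(1)^2=0$ on $\PP^1$. The measures have mass $\delta$, and above large primes they are concentrated at the Gauss norm of $B$.

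The section has norm at most $1$ at all finite places. By \eqref{eq:congruence}, it has norm at most $1/p$ at the Gauss norms above $p\in\mathcal P$. With \eqref{eq:minkowski}, we obtain
\[
\bar{\mathbf M}\cdot\bar L_m\geq\delta\bigl(2^{-b-1}\vartheta/\mu-O(\log n)\bigr)\gg n_1\cdots n_m .
\]
Finally, replace each $\bar L_{\psi_i}$ by $\bar L_i+[r]$. The terms that contain $[r]$ are $\ll n_2\cdots n_m$, so they are negligible.
\end{proof}

\section{Parallel transport at every place}\label{sec:transport}

For $z\in B$, let $z+\tau$ be the nearby point with \'etale coordinates $z_j+\tau_j$. Let
\[
Y_n(z;\tau)=\sum_\alpha Y_{n,\alpha}(z)\tau^\alpha
\]
be the parallel transport for $\nabla_n$ from $z$ to $z+\tau$. Arbitrarily large primes can occur in the denominators of this series, and their total contribution would be too large. We remove them by changing the series beyond order $n$.

\begin{lemma}\label{lem:transport}
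After shrinking $B$, there is an integer $C_0$ such that, for every $\varepsilon>0$ and all large $n$, one can find numbers $S_v,R_v\geq1$, almost all equal to $1$, with
\[
\sum_v\log S_v\leq\varepsilon n,\qquad \sum_v\log R_v=O_\varepsilon(1),
\]
and with the following property. For every place $v$ and every $z\in B(\CC_v)$, there is a matrix $\widetilde Y(\tau)$, analytic on the polydisc $|\tau|_v<R_v^{-1}\|z\|_v^{-C_0}$, such that
\begin{enumerate}[\rm (a)]
\item $\widetilde Y$ has operator norm at most $S_v$ on this polydisc;
\item $\widetilde Y$ and $Y_n(z;\tau)$ agree in all degrees $\leq n$;
\item $\widetilde Y(\tau)$ maps the cone over $Z_z$ into the cone over $Z_{z+\tau}$, for every $n$-horizontal $Z$.
\end{enumerate}
On the same polydisc, $z+\tau$ is defined, and $\|z+\tau\|_v/\|z\|_v$ equals $1$ if $v$ is finite and is at least $\exp(-1/2)$ otherwise.
\end{lemma}

\begin{proof}
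In this proof, $C$ and $c_v\geq1$ denote constants that depend only on the system, with $c_v=1$ for almost all $v$. The last assertion follows from the implicit function theorem.

Say that $G\in K[B]$ has \emph{size} at most $k\geq1$ if its coordinates are polynomials of degree at most $k$ in $z_1,\dots,z_b,1/\Delta$. At finite places we then have
\begin{equation}\label{eq:size}
|G(z)|_v\leq|G|_v\,(c_v\|z\|_v)^{Ck},
\end{equation}
where $|G|_v$ is the Gauss norm. The entries of $Y_{n,\alpha}$ have size $O(|\alpha|)$, uniformly in $n$.

We recall the theorem of Dwork and Robba \cite{DR80}, \cite[Chapter IV, \S3]{DGS}. Suppose that a system of rank $\nu$ with rational coefficients has a basis of solutions in the generic disc of radius $\rho\leq1$, and write $\partial^jY=\Gamma^{(j)}Y$. Then
\[
|\Gamma^{(j)}/j!|_v\leq\rho^{-j}\,p^{(\nu-1)\lfloor\log_pj\rfloor}\max_{0\leq i<\nu}|\Gamma^{(i)}|_v .
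\]
We apply this in each variable to $\nabla_n$, viewed as a system over $K(z_1,\dots,z_b)$, and we use Leibniz's rule. The generic radii do not depend on $n$, because the $\nabla_n$ are isomorphic, and almost all of them equal $1$ by (A3). Thus
\begin{equation}\label{eq:DR}
|Y_{n,\alpha}|_v\leq\bigl(|q(n)|_v^{-1}\,p^{\lfloor\log_p|\alpha|\rfloor}\bigr)^Cc_v^{|\alpha|}.
\end{equation}
Note that the sum of $\log|q(n)|_v^{-1}$ over the finite places is $O(\log n)$.

Let $\varepsilon'$ be small in terms of $\varepsilon$. Since the roots of $q$ are rational, there is $C_1\geq1$ such that no prime $p>C_1n$ divides $q(n_0)\cdots q(n)$. We distinguish four kinds of places. For the first three we take $\widetilde Y=Y_n$.

\smallskip
\emph{Archimedean places.} We have $\Gamma_j(n)=O(n\|z\|_v^C)$. Gronwall's inequality allows $S_v=\exp(\varepsilon'n)$ and $R_v=C/\varepsilon'$.

\smallskip
\emph{Primes $p\leq\varepsilon'n$.} Use $|\alpha|^C\leq(Cn)^C\exp(|\alpha|/n)$ in \eqref{eq:DR}. This allows $S_v=(Cn/|q(n)|_v)^C$ and $R_v=c_v^C\exp(1/n)$. By Chebyshev's bound, the contributions to the two sums are $O(\varepsilon'n)$ and $O(1)$.

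\smallskip
\emph{Primes $\varepsilon'n<p\leq C_1n$.} Use $\lfloor\log_p|\alpha|\rfloor\leq|\alpha|/p$. This allows $S_v=|q(n)|_v^{-C}$ and $R_v=p^{C/p}$. The contributions are $O(\log n)$ and $O(\log(C_1/\varepsilon'))$.

\smallskip
\emph{Primes $p>C_1n$.} Let $\mathcal T\subset B\times B\times\mathrm{GL}_r$ be the Zariski closure of the formal graph of $Y_{n_0}$. It is the Picard--Vessiot groupoid of $\nabla_{n_0}$. It is smooth over $B\times B$, its fibres being torsors under the differential Galois group. Its points carry fibres of $n_0$-horizontal varieties to fibres, since this is a closed condition.

Shrink $B$ so that $\tau$ and certain entries $y$ of $Y-1$ are \'etale coordinates on $\mathcal T$ along the unit section, relative to the first factor $B$. The implicit function theorem parametrizes $\mathcal T$ formally as $Y=\Phi(z;\tau,y)$. The coefficients of $\Phi$ in degree $k$ have size $O(k)$. Outside a fixed finite set of places, they all have Gauss norm at most $1$.

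Let $y_n(z;\tau)$ consist of the chosen entries of $Y_{n_0}-1$, truncated after degree $n$. Put $M_*=M(n-1)\cdots M(n_0)$ and
\[
\widetilde Y=M_*(z+\tau)\,\Phi\bigl(z;\tau,y_n(z;\tau)\bigr)\,M_*(z)^{-1}.
\]
Properties (b) and (c) hold by construction. Since $p>C_1n$, the coefficients of $y_n$, of $M_*^{\pm1}$, and hence of $\widetilde Y$, have Gauss norm at most $1$. The coefficient of $\tau^\alpha$ in $\widetilde Y$ has size $O(|\alpha|+n)$, and it equals $Y_{n,\alpha}$ if $|\alpha|\leq n$. So its size is $O(|\alpha|)$ in all cases. By \eqref{eq:size}, we may take $S_v=R_v=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:height}}\label{sec:descent}

The theorem follows from a descent on horizontal subvarieties.

\begin{proposition}\label{prop:descent}
For every $C$, there are $c>0$, $C'$ and a proper closed subset $B'\subset B$, defined over $\Qb$, with the following property. Let $(n_1,\dots,n_m)$ be sufficiently lacunary. For each $i$, let $Z_i$ be $n_i$-horizontal, of complexity at most $C$, and contained in the hyperplane $a_{n_i}X=0$. Let $z\in(B\setminus B')(\Qb)$, and let $x_i\in Z_{i,z}(\Qb)$ satisfy
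\[
h(x_i)\leq c\,n_i\,h^+(z).
\]
Then there are $n_i$-horizontal varieties $Z_i'\subset Z_i$ containing $(z,x_i)$, of complexity at most $C'$, with $Z_i'\neq Z_i$ for some $i$.
\end{proposition}

\begin{proof}[Deduction of Theorem \ref{thm:height}]
Start with a bound $C$ for the complexity of the hyperplanes $a_nX=0$, and iterate $C\mapsto C'$ a total of $m(r-2)+1$ times. Let $c$ be the least of the constants obtained, and let $B^0$ be the complement of the closed sets obtained.

Suppose that the inequality of the theorem fails at $z\in B^0(\Qb)$ for infinitely many $n$. Among these indices, choose a tuple that is sufficiently lacunary for every stage, and apply the proposition repeatedly, starting from the hyperplanes. The sum of the fibre dimensions starts at $m(r-2)$ and drops at each stage. This is impossible.
\end{proof}

We now prove the proposition. If some $x_i$ is singular on $Z_{i,z}$, we conclude by Lemma~\ref{lem:complexity}(c). So we assume that every $x_i$ is a smooth point.

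\subsection{The auxiliary section}

Let $K'$ be a common field of definition of the $Z_i$, with $[K':K]\ll1$. Let $e_i$ be the dimension of the fibres of $Z_i$. Let $\widetilde B$ be the projective closure of the graph of the Chow maps, and let $\X$ be the closure of $Z_1\times_B\dots\times_BZ_m$ in $\widetilde B\times(\PP^{r-1})^m$. It is geometrically irreducible, of dimension $e=b+\sum e_i$. Our choice of $m$ gives
\[
e+1=\sum_i(e_i+1).
\]
Let $\bar O_i$ be the bundle of the $i$-th projection to $\PP^{r-1}$, put $\bar L_i=\bar L_{Z_i}$, and set
\[
\bar N=\sum_i\frac{\bar O_i}{n_i},\qquad
\bar T=\bar H+\sum_i\frac{\bar O_i+\bar L_i}{n_i},\qquad
\Pi=\prod_in_i^{-e_i}.
\]

The Chow form of a variety provides equations that define it as a set, and as a scheme along its smooth locus \cite[\S1]{Ca92}. For $Z_i$, these are bihomogeneous polynomials with integer coefficients in $\mathrm{Ch}_{Z_i}$ and $X_i$. They belong to a finite list that depends only on $r$ and $C$.

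\begin{lemma}\label{lem:volumes}
On $\X$, we have $\bar T^{e+1}\ll\Pi$ and $\bar N^{e+1}\gg\Pi$.
\end{lemma}

\begin{proof}
On $\widetilde B\times(\PP^{r-1})^m$, the top power of $\bar T$ is $\ll\prod n_i^{1-r}$, because $\bar L_i\preceq Cn_i\bar H$ and $\bar{\mathcal O}(1)^r=0$ on $\PP^{r-1}$. Impose the equations of $Z_1,\dots,Z_m$ in turn. At the $i$-th step, Lemma~\ref{lem:bezout} applies with a bounded multiple of $n_i\bar T$, and the codimension is $r-1-e_i$. This gives the first bound.

For the second, we have
\[
\bar N^{e+1}\geq\frac{\Pi}{n_1\cdots n_m}\prod_i\bar O_i^{\,e_i+1}.
\]
By (F3), applied after flattening over a model of $B$, the last product equals $\bar L_1\cdots\bar L_m+O(n_2\cdots n_m)$. Let $W_i$ be the span of $Z_i$. In the proof of Lemma~\ref{lem:complexity} we saw that $\bar L_{W_i}\preceq C_1(\bar L_i+[1])$ with $C_1\ll1$. Proposition~\ref{prop:positive} now gives the bound.
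\end{proof}

Since $\bar N^e\bar H\leq\bar T^{e+1}$, fact (F2) provides a rational number $\eta\in(0,1)$, depending only on the system and on $C$, a sufficiently divisible integer $D$, and a small global section $P$ of $D(\bar N-\eta\bar H)$ over $K'$. We view $P$ as a function on the product of the affine cones, homogeneous of degree $D/n_i$ in $X_i$. For all places $v$ and all points $(z',X_1,\dots,X_m)$,
\begin{equation}\label{eq:small}
|P(z',X_1,\dots,X_m)|_v\leq\|z'\|_v^{-\eta D}\prod_i|X_i|_v^{D/n_i}.
\end{equation}

\subsection{The index}

For each $i$, choose $r-1-e_i$ of the equations of $Z_i$, and a maximal minor $J_i$ of their Jacobian matrix in $X_i$, such that $J_i(z,x_i)\neq0$. Let $\X^\circ$ be the part of $\X$ above $B$ where no $J_i$ vanishes. It is smooth and contains $\xi_0=(z,x_1,\dots,x_m)$.

Locally for the complex topology, parallel transport identifies $\X^\circ$ with a product $F_0\times F_1\times\dots\times F_m$. Here $F_0$ is open in $B$, and $F_i$ is open in a fibre of $Z_i$. Give weight $1$ to the coordinates of $F_0$ and weight $n_i$ to those of $F_i$. The \emph{index} $\ind_\xi$ of a function or section at $\xi$ is the least weight of a monomial in its Taylor series.

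The index has an algebraic description. Let $\xi=(z',X_1,\dots,X_m)$. The homogeneous coordinates that are not differentiated in $J_i$ give a local parametrization $X_i(u_i)$ of the cone over $Z_{i,z'}$, with $X_i(0)=X_i$. Write
\begin{equation}\label{eq:taylor}
P\bigl(z'+\tau,\ (Y_{n_i}(z';\tau)X_i(u_i))_i\bigr)=\sum_\beta P_\beta(\xi)\,\tau^\alpha u_1^{\gamma_1}\cdots u_m^{\gamma_m},
\end{equation}
where $\beta=(\alpha,\gamma_1,\dots,\gamma_m)$ has weight $w(\beta)=|\alpha|+\sum n_i|\gamma_i|$. The section $P_\beta$ is regular on $\X^\circ$, defined over $K'$, and of degree $D/n_i-|\gamma_i|$ in $X_i$. It is obtained from $P$ by applying $|\alpha|$ horizontal vector fields and then, for each $i$, $|\gamma_i|$ vector fields tangent to the $i$-th cone. Hence
\begin{equation}\label{eq:index}
\ind_\xi P=\min\{w(\beta):P_\beta(\xi)\neq0\},\qquad
\ind_\xi P_\beta\geq\ind_\xi P-w(\beta).
\end{equation}

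\begin{lemma}\label{lem:leading}
Let $Y\subset\X$ be an integral subvariety that meets $\X^\circ$, and let $w$ be the index of $P$ at its generic point. Choose $\beta$ of weight $w$ with $P_\beta|_Y\neq0$. Then $P_\beta\prod J_i^{2|\gamma_i|}$ restricts on $Y$ to a small section of a bundle $\bar L$ such that
\[
D(\bar N-\eta\bar H)+[3\eta D/4]+C_2w\,\bar T-\bar L
\]
is nef, where $C_2\ll1$.
\end{lemma}

\begin{proof}
Let $\xi=(z',X_1,\dots,X_m)\in(Y\cap\X^\circ)(\CC_v)$. Normalize the $X_i$ and the Chow coordinates to have norm $1$. Apply Lemma~\ref{lem:transport} to each $n_i$, with $\varepsilon=\eta/(8m)$. This gives $\widetilde Y_i$, $S_{i,v}$ and $R_{i,v}$.

By properties (b) and (c), replacing $Y_{n_i}$ with $\widetilde Y_i$ in \eqref{eq:taylor} amounts to adding to $u_i$ a series of order greater than $n_i$ in $\tau$. Such a substitution does not change the terms of least weight. Since $\ind_\xi P\geq w$, the coefficient $P_\beta(\xi)$ is unchanged.

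By the implicit function theorem, $X_i(u_i)$ is analytic for $|u_i|_v<|J_i(\xi)|_v^2/c_v$, where $c_v=1$ at finite places and $c_v\ll1$ otherwise. Its norm there is at most $1$ at finite places and at most $2$ otherwise. Let $\epsilon_v$ be $0$ or $1$ according as $v$ is finite or not. Cauchy's inequality and \eqref{eq:small} give
\begin{multline*}
\Bigl|P_\beta(\xi)\prod_iJ_i(\xi)^{2|\gamma_i|}\Bigr|_v\\
\leq\|z'\|_v^{C_0|\alpha|-\eta D}\exp(\epsilon_v\eta D/2)\prod_i(2^{\epsilon_v}S_{i,v})^{D/n_i}R_{i,v}^{|\alpha|}c_v^{|\gamma_i|}.
\end{multline*}
The logarithms of the factors that do not depend on $z'$ sum over $v$ to a number
\[
\kappa\leq\eta D/2+m\varepsilon D+mD/n_1+O(w)\leq3\eta D/4+O(w).
\]
If $J_i$ has bidegree $(k_i,k_i')$ in $(X_i,\mathrm{Ch}_{Z_i})$, we may therefore take
\[
\bar L=D(\bar N-\eta\bar H)+C_0|\alpha|\bar H+\sum_i|\gamma_i|\bigl((2k_i-1)\bar O_i+2k_i'\bar L_i\bigr)+[\kappa].
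\]
It remains to note that $|\alpha|\leq w$ and $|\gamma_i|\leq w/n_i$.
\end{proof}

Apply the lemma to the closed point defined by $\xi_0$. The $\bar L$-height of $\xi_0$ is then nonnegative. Its $\bar N$-height is at most $mc\,h^+(z)$, and its $\bar T$-height is $\ll h^+(z)$ by Lemma~\ref{lem:complexity}(a). With $c=\eta/(8m)$, we obtain
\[
0\leq\bigl(-\eta D/8+O(\ind_{\xi_0}P)\bigr)\,h^+(z).
\]
Hence there is $\sigma\in(0,1)$, depending only on the system and on $C$, such that
\begin{equation}\label{eq:large}
\ind_{\xi_0}P\geq\sigma D .
\end{equation}

\subsection{A product theorem along the connection}

Put $D'=\sigma D/(e+1)$. For $1\leq j\leq e+1$, the loci $\{\ind P\geq jD'\}$ are nested proper closed subsets of $\X^\circ$. They contain $\xi_0$, by \eqref{eq:large}. Two consecutive ones, say for $j$ and $j+1$, have the same dimension at $\xi_0$, so they share a geometric component through $\xi_0$. Let $Z$ be its closure, $k$ its codimension, and $\nu$ the number of its conjugates over $K'$.

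Let $\mathcal I$ be the ideal generated by the $P_\beta$ with $w(\beta)<jD'$. By \eqref{eq:index}, its elements have index at least $D'$ along $Z$.

Work at a general point of $Z$, and write $T_i$ for the tangent space of $F_i$. Complete a basis of the tangent space $TZ$ by coordinate vectors, taking as many as possible from $T_0$, then from $T_1$, and so on. Let $k_i$ be the number taken from $T_i$. The corresponding coordinate slice is transversal to $Z$. At a general point $\mathcal O/\mathcal I$ is Cohen--Macaulay, so its length along $Z$ equals its length on the slice. Counting the monomials of weight less than $D'$ gives
\[
\length(\mathcal O_{\X,Z}/\mathcal I)\geq\frac{D'^{\,k}}{k!\,\prod_{i\geq1}n_i^{k_i}}.
\]

On every integral subvariety that strictly contains $Z$, the generic index of $P$ is less than $jD'\leq D$. By Lemma~\ref{lem:leading}, we can apply Lemma~\ref{lem:bezout} to the union of the conjugates of $Z$, with a bounded multiple of $D\bar T$. Using Lemma~\ref{lem:volumes}, we find
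\begin{equation}\label{eq:bezout}
\nu\,\bar T^{\dim Z+1}\cdot Z\ll\prod_{i\geq1}n_i^{k_i-e_i}.
\end{equation}

Let $B_1$ be the projection of $Z$ to the closure of $B$, and let $l_0=\dim B_1$. Define $l_i$ so that the projection of $Z$ to the variables $(z',X_1,\dots,X_i)$ has dimension $l_0+\dots+l_i$. Then $H^{l_0}\prod O_i^{l_i}\cdot Z\geq1$, and \eqref{eq:bezout} gives
\[
n_1^{\theta_1}\prod_{i\geq2}(n_i/n_{i-1})^{\theta_i}\ll1,
\qquad\text{where }\ \theta_i=\sum_{i'\geq i}(e_{i'}-k_{i'}-l_{i'}).
\]
Put $T_{\geq i}=T_i\oplus\dots\oplus T_m$. By the choice of the $k_i$, the sum $\sum_{i'\geq i}(e_{i'}-k_{i'})$ is the dimension of the projection of $TZ$ to $T_{\geq i}$. The sum $\sum_{i'\geq i}l_{i'}$ is the dimension of $TZ\cap T_{\geq i}$. So $\theta_i\geq0$, and lacunarity forces $\theta_i=0$ for all $i\geq1$. The projection and the intersection thus coincide, and
\begin{equation}\label{eq:split}
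TZ=\bigoplus_{i=0}^m(TZ\cap T_i),\qquad\dim(TZ\cap T_i)=l_i .
\end{equation}
The right-hand side of \eqref{eq:bezout} is now $\prod n_i^{-l_i}$. Expanding the left-hand side, we obtain, for every $i$,
\begin{equation}\label{eq:bounds}
\nu\,\bar H^{l_0+1}\prod_{i'}\bar O_{i'}^{\,l_{i'}}\cdot Z\ll1,\qquad
\bar O_i\cdot\bar H^{l_0}\prod_{i'}\bar O_{i'}^{\,l_{i'}}\cdot Z\ll n_i .
\end{equation}

By the projection formula, the first bound shows that $B_1$ has bounded degree and height, and is defined over a field of bounded degree. By Northcott's theorem, it belongs to a finite set that depends only on the system and on $C$. Let $B'$ be the union of the members of this set of dimension less than $b$, intersected with $B$. Since $z\in B_1$ and $z\notin B'$, we have $l_0=b$.

By \eqref{eq:split}, $TZ$ now contains $T_0$. So the projection $Z_i'$ of $Z$ to $Z_i$ is $n_i$-horizontal, with fibres of dimension $l_i$. By dimension, $Z$ is the closure of the fibre product of the $Z_i'$. As $Z\neq\X$, some $Z_i'$ differs from $Z_i$.

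The first bound in \eqref{eq:bounds} controls the degrees of the fibres of the $Z_i'$ and their fields of definition. The second, with the projection formula and (F3), gives $\bar H^b\cdot\bar L_{Z_i'}\ll n_i$. By (F2), it follows that $\bar L_{Z_i'}\preceq C'n_i\bar H$ with $C'\ll1$. This proves Proposition~\ref{prop:descent}, and with it Theorem~\ref{thm:height}. \qed

\section{From families of curves to algebraic power series}\label{sec:curves}

\subsection{The system attached to a family of covers}

Let $B$ be an irreducible variety of dimension $b\geq1$ over $\Qb$. Consider a family of covers $t:\mathcal C\to\PP^1$ of degree $d\geq2$ over $B$, with general branching. Assume that it has a section $o$ above $0$ at which $t$ is a local parameter, and that $(\lambda_1:\dots:\lambda_r)$ is generically finite. In particular, $r\geq2$.

We freely replace $B$ by a finite \'etale cover of a dense open subset. We may then assume that the reduced fibres $S_0$ and $S_\infty$ of $t$ are unions of disjoint sections. Put $S=S_0\cup S_\infty$ and $U=\mathcal C\setminus S$.

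We first work over $F=K(B)$. Let $\mathcal Q\subset F(s)$ be the principal ideal domain of functions that are finite at infinity and have poles only at rational numbers. Let $V$ be the cokernel of
\begin{equation}\label{eq:derham}
\mathcal Q\otimes\mathcal O(U)\longrightarrow\mathcal Q\otimes\Omega^1(U),\qquad
G\longmapsto s^{-1}dG-G\,dt/t .
\end{equation}
The class of $\omega$ represents $t^{-s}\omega$ modulo exact forms.

At a point of $S$ where $t$ has order $k\neq0$, the map \eqref{eq:derham} multiplies the leading coefficient of a pole of order $j$ by $-(j/s+k)$. This is a unit of $\mathcal Q$. By Riemann--Roch, $V$ is therefore also the cokernel of
\begin{equation}\label{eq:finite}
\mathcal Q\otimes H^0(\mathcal O(E))\longrightarrow\mathcal Q\otimes H^0(\Omega^1(S+E)),
\end{equation}
for any large effective divisor $E$ supported on $S$. The same computation shows that \eqref{eq:finite} is injective modulo every maximal ideal of $\mathcal Q$. So $V$ is free. Its fibre at $s=\infty$ is $\Omega^1(U)/\mathcal O(U)\,dt$, which has dimension $r$.

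Multiplication by $t$ identifies the cokernels at $s$ and at $s+1$. Let $M(s)$ be its matrix in a basis of $V$. The eigenvalues of $M(\infty)$ are the values of $t$ at the ramification points, namely the $\lambda_i$. Thus (A1) holds.

If $\xi_j$ lifts $\partial_j$ to a derivation of $\mathcal O(U)$, the operators
\[
\omega\longmapsto\mathrm{Lie}_{\xi_j}\omega-s\,(\xi_jt/t)\,\omega
\]
define an integrable connection on $V[s]$, compatible with $M$. Its matrices have at most a simple pole at $s=\infty$. After shrinking $B$ and choosing $q$ and $n_0$, we have data as in Section~\ref{sec:family}. We may also assume that our basis specializes, at every complex point of $B$, to a basis of the module built from the fibre.

For large rational $s$, the complex \eqref{eq:finite} computes logarithmic de Rham cohomology twisted by $t^{-s}$, and $\nabla_s$ is its Gauss--Manin connection. For an integer $n\geq n_0$, this cohomology is $H^1(\mathcal C\setminus S_0,S_\infty)$. We let $a_n$ be the linear form
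\[
a_n(\omega)=\operatorname{Res}_o(t^{-n}\omega).
\]

\begin{lemma}\label{lem:galois}
Condition {\rm(A2)} holds.
\end{lemma}

\begin{proof}
The transpositions at the $\lambda_i$ and their conjugates generate a normal subgroup of the monodromy group of the cover. Its orbits define an intermediate cover that is unramified over $\mathbb G_m$ and at the image of $o$. That cover is trivial. So the subgroup is transitive, and it is the full symmetric group.

Over $\Omega$, consider the direct image of the $\mathcal D$-module $\mathcal O_U$ under the finite map $t:U\to\mathbb G_m$. It is the sum of $\mathcal O$ and the minimal extension of the standard representation, which is simple. The difference module $V\otimes\Omega(s)$ is its Mellin transform, that is, its localization at the nonzero polynomials in $s=t\,d/dt$ (see \cite{LS91}). This localization kills $\mathcal O$, and it sends a simple module to a simple or zero module. So the Galois group $\mathcal G$ acts irreducibly.

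Over $\Omega((1/s))$, every object of the tensor category generated by $V$ splits canonically according to the eigenvalues of the shift at infinity. Letting each eigenvalue act on its own summand defines a point $\gamma$ of $\mathcal G$ over an extension field. It acts on $V$ as $\operatorname{diag}(\lambda_1,\dots,\lambda_r)$.

The group $\mathcal G/\mathcal G^0$ is cyclic \cite[Proposition 1.20]{PS97}. Its nontrivial characters correspond to equations $y(s+1)=\zeta y(s)$, with $\zeta\neq1$ a root of unity, and $\gamma$ acts nontrivially on these. So $\gamma$ generates $\mathcal G/\mathcal G^0$.

The Lie algebra of $\mathcal G$ is stable under conjugation by $\gamma$. By condition (ii), it is spanned by diagonal matrices and by some elementary matrices $E_{ij}$. The directed graph of these pairs $(i,j)$ is strongly connected. Otherwise a nonzero proper coordinate subspace would be stable under $\mathcal G^0$ and $\gamma$, hence under $\mathcal G$. Taking brackets, we obtain every $E_{ij}$, so $\mathcal G\supset\mathrm{SL}_r$.
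\end{proof}

\begin{lemma}\label{lem:curvature}
Condition {\rm(A4)} holds, after renumbering the coordinates $z_j$.
\end{lemma}

\begin{proof}
Choose a prime $\ell>d$, adjoin the $\ell$-th roots of unity to $K$, and let $\mathcal C'\to\mathcal C$ be the cover $y^\ell=t$. It is totally ramified along $S$. Its genus $g'$ satisfies $2g'-2=\ell r-|S|>0$.

Suppose that the Kodaira--Spencer map $H^0(\mathcal C',\Omega^1)\to H^1(\mathcal C',\mathcal O)$ vanishes along every $\partial_j$. By Torelli's theorem, all fibres of $\mathcal C'$ are then isomorphic. They have finitely many automorphisms, so there are finitely many possibilities for $(\mathcal C,S)$, and for $\dv t$. Hence $(\lambda_1:\dots:\lambda_r)$ is constant, a contradiction. We may therefore assume that the map along $\partial_1$ is nonzero on the eigenspace of $H^1(\mathcal C')$ spanned by classes $y^{-a}\omega$, for some $0\leq a<\ell$.

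By Katz's formula \cite[Theorem 3.2]{Ka72}, the inverse Cartier isomorphism identifies the Frobenius pullback of the Kodaira--Spencer map, up to sign, with the map induced by the $p$-curvature on the graded pieces of the conjugate filtration. Hence, at every place above a large prime $p$, the $p$-curvature along $\partial_1$ is nonzero on the eigenspace of index $a'=pa-\ell\lfloor pa/\ell\rfloor$. Put $s_0=n_0+a'/\ell$. This eigenspace is $\nabla_{s_0}$ if $a'\neq0$, and is a subquotient of $\nabla_{s_0}$ if $a'=0$. So $\nabla_{s_0}$ has nonzero $p$-curvature along $\partial_1$.

Since $q$ has rational roots, there is $\varepsilon>0$ such that $q(s_0+j)$ is a $p$-adic unit for all integers $0\leq j\leq\varepsilon p$. For these $j$, the matrices $M$ identify $\nabla_{s_0+j}$ with $\nabla_{s_0}$ modulo $p$. Finally, $s_0\equiv n_0-\lfloor pa/\ell\rfloor\pmod p$. So we may take for $I$ the interval $-a/\ell+(\varepsilon/3,2\varepsilon/3)$, reduced modulo $1$.
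\end{proof}

\begin{proposition}\label{prop:admissible}
After replacing $B$ by a finite \'etale cover of a dense open subset, the system is admissible.
\end{proposition}

\begin{proof}
It remains to check (A3) and (A5). The connection $H^1(\mathcal C\setminus S_0,S_\infty)$ has regular singularities. It is an iterated extension of $H^1(\mathcal C)$ and of trivial connections.

For $H^1(\mathcal C)$, the identity component of the closure of the monodromy group is semisimple \cite[Corollaire 4.2.9]{De71}. The closure for $\nabla_{n_0}$ thus has a unipotent radical. After a finite \'etale cover it is connected, and then it has no nontrivial character. At almost all places, $H^1(\mathcal C)$ has a Frobenius structure, so its solutions converge in the generic open unit polydisc \cite[\S3]{Ka73}. This property passes to extensions by variation of constants. So (A3) holds.

Taking the residue at $o$ commutes with the connection, and $a_{n+1}M(n)=a_n$. If the $a_n$ were zero, the expansion at $o$ of every function on $U$ would be a Laurent polynomial in $t$, which contradicts $d\geq2$. The bounds on degree and height follow from Eisenstein's theorem over $K[B]$, applied to the expansions at $o$ of finitely many forms.
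\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

A field $L\subset\CC((t))$ amounts to a cover together with an unramified point $o$ above $0$. Since $d\geq2$, the cover has a branch point in $\CC^*$. Number the branch points, and scale so that $\lambda_1=1$. For given $d$ and $g$, the resulting objects with general branching are the complex points of a Hurwitz space. This space is of finite type over $\Qb$, it carries a universal family, and the map that records the branch points has finite fibres \cite{RW06}.

Call a point \emph{bad} if its field contains a regular $f\notin\CC[t,t^{-1}]$ with $\mathcal Z(f)$ infinite. We must show that the $\Qb$-Zariski closure of the set of bad points is finite.

Suppose that it has a component $B$ of positive dimension. The bad points remain dense after the replacements of Proposition~\ref{prop:admissible}. So the open set of Theorem~\ref{thm:height} contains a bad point $z\in B^0(\CC)$. Let $f=\sum a(n)t^n$ be a corresponding series.

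The form $f\,dt/t$ is regular on $U_z$. Let $v(s)\in\CC(s)^r$ be the coordinate vector of its class. For large $n$,
\[
a(n)=a_n(z)\,v(n).
\]
As $f$ is not a Laurent polynomial, $v$ is nonzero. Clearing denominators, we get a nonzero $v\in\CC[s]^r$ such that $a_n(z)v(n)=0$ for infinitely many $n$.

The coordinates of $z$ and the coefficients of $v$ generate a $\Qb$-algebra of finite type. Specialize it to $\Qb$, keeping $z$ in $B^0$ and $v$ nonzero. All the equations $a_n(z)v(n)=0$ persist. For large $n$, the vector $v(n)$ is nonzero and has height $O(\log n)$. This contradicts Theorem~\ref{thm:height}. \qed

\subsection{Proof of Corollary \ref{cor:main}}

In (a), the field $\CC(t,\sqrt P)$ has general branching and determines $P$. The series $Q/\sqrt P$ is regular and irrational.

In (b), let $f$ be the inverse of $P$. It is integral over $\CC[t]$, and the field $\CC(f)$ has general branching. This field determines $f$, as the only element of the form $t+O(t^2)$ whose sole pole is a simple one above $\infty$. So (a) and (b) follow from Theorem~\ref{thm:main}.

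For (c), the map $(t,A)\mapsto A(t,\cdot)$ to the space of monic polynomials is a submersion. By Bertini's theorem, a general $A$ is irreducible, and the curve $t\mapsto A(t,\cdot)$ meets the discriminant hypersurface transversally, at smooth points. The cover is then simply branched over $\CC$, at two or more points, none of which is $0$. Its genus is bounded in terms of $d$ and $h$.

Replacing $A(t,y)$ by $A(t+c,y)$ replaces the $\lambda_i$ by $\lambda_i-c$. For all but finitely many $c$, these numbers satisfy (ii), and their ratios avoid those of the finitely many exceptional fields. These conditions therefore hold on a dense Zariski open set of polynomials $A$. The roots of such an $A$ are integral over $\CC[t]$ and irrational, so Theorem~\ref{thm:main} applies. \qed

\end{document}
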